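# Almost Optimal Algorithms for Bounded Edit Distance with Metric Weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cassis, Kociumaka, and Wellnitz (FOCS'23) compute the weighted edit distance $k$ of two strings of length at most $n$ in $\tilde O(n+\sqrt{nk^3})$ time. Their conditional lower bound, whose instances have metric weights, matches this for $k\ge\sqrt n$. For $n^{1/3}<k<n^{1/2}$, it leaves room for a running time of about $n+k^{5/2}$.

We close this gap for all metric weight functions with a deterministic $\tilde O(n+k^{5/2+o(1)})$-time algorithm. The weights may be arbitrary real numbers, normalized so that every edit costs at least one. We also derive the lower bound from the Strong Exponential Time Hypothesis (SETH), since the APSP Hypothesis on which it rested has been refuted. Under SETH, the complexity for metric weights is therefore $n+\min\{k^{5/2},\sqrt{nk^3}\}$, up to subpolynomial factors, for all $k\le n$.

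## 1 Introduction

The weighted edit distance $\mathrm{ed}^w(X,Y)$ is the least cost of an alignment of strings $X$ and $Y$, where a function $w$ on $(\Sigma\cup\{\varepsilon\})^2$ prices each insertion, deletion, and substitution. The function is *normalized* if $w(a,a)=0$ and $w(a,b)\ge1$ for $a\ne b$. In the bounded setting, running times depend on both the length $n$ and the distance $k$.

For unit weights, Landau and Vishkin [LV88] achieve $O(n+k^2)$ time. For general normalized weights, Das, Gilbert, Hajiaghayi, Kociumaka, and Saha [DGHKS23] achieve $O(n+k^5)$, which Cassis, Kociumaka, and Wellnitz [CKW23] improve to $\tilde O(n+\sqrt{nk^3})$. Here $\tilde O$ hides factors polylogarithmic in $n$.

The conditional lower bound of [CKW23] matches their algorithm for $k\ge\sqrt n$, but gives only $k^{5/2-o(1)}$ for smaller $k$. They name the range $n^{1/3}\le k\le n^{1/2}$ as their main open problem. Their hard instances have symmetric edit costs in $[1,2]$, so their weight function is a metric. This suggests the following question.

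> *Can bounded edit distance with real metric weights be computed in about $n+k^{5/2}$ time?*

### 1.1 Our Results

The answer is yes.

**Main Theorem 1.** *Given strings $X,Y$ of length at most $n$ and oracle access to a normalized metric $w$ on $\Sigma\cup\{\varepsilon\}$, we can deterministically compute $k=\mathrm{ed}^w(X,Y)$ and an optimal alignment in $\tilde O(n+k^{5/2+o(1)})$ time.*

The factor $k^{o(1)}$ is $2^{O(\sqrt{\log k\log\log k})}$. For every constant $\kappa\in(1/3,1/2)$, the theorem improves polynomially on [CKW23] at $k=n^\kappa$. It extends the range of near-linear time from $k\le n^{1/3}$ to $k\le n^{2/5-o(1)}$.

The lower bound of [CKW23] assumes the APSP Hypothesis, which Alman and Vassilevska Williams [AVW26] have refuted. To justify calling the algorithm almost optimal, we replace the first half of that reduction.

**Main Theorem 2.** *Let $\delta>0$ and $0<\kappa\le1$ be constants. Assuming SETH, no algorithm decides $\mathrm{ed}^w(X,Y)\le k$, for strings of length at most $n$ and thresholds $k\le n^\kappa$, in time $O(n^{\min\{2.5\kappa,\;0.5+1.5\kappa\}-\delta})$. This holds even for metrics whose nonzero values are rationals in $[1,2]$ with a common $O(\log n)$-bit denominator.*

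Reading the input takes linear time. Hence the faster of our algorithm and that of [CKW23] is optimal for metric weights, up to subpolynomial factors, at every $\kappa$.

### 1.2 Related Work

For *integer* weights, Gorbachev and Kociumaka [GK25] achieve $\tilde O(n+k^{5/2})$ time. For integer metrics, Wang [Wan26] achieves $O(n+k^2)$. Neither result extends to exact computation with real weights, because clearing denominators multiplies $k$.

For real weights, a $(1+\epsilon)$-approximation takes $\tilde O(n+k^2)$ time for fixed $\epsilon$; see [Wan26] for metrics and Gorbachev [Gor26] for general weights. Boneh, Gorbachev, and Kociumaka [BGK25] study the dynamic problem and restate the gap for $n^{1/3}<k<n^{1/2}$.

We build on several earlier ideas. Self-edit distance and box decompositions come from [CKW23]. The use of core-sparse Monge matrices, and the recursion that refines an approximate alignment, follow [GK25, GGK25]. Measuring positions by total deletion cost appears in [MTW26, DKK26, Wan26].

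## 2 Technical Overview

### 2.1 The Algorithm

Divide and conquer reduces the problem to strings that consist of $O(k)$ periodic *zones* and $O(k^2)$ other characters. The method of [CKW23] handles the latter in $\tilde O(k^{5/2})$ time. For the zones, we make three improvements. Suppose for now that their periods have length about $k$.

**Improvement 1: Few periods matter.** A zone contains diagonals of cost zero, which we call *lanes*. With metric weights, paths that touch a lane are easy to handle. A path that avoids the lanes loses a constant against them every $O(e)$ periods, where $e$ is a parameter of the period that we call its *endurance*. A potential argument shows that it suffices to process $\tilde O(e)$ periods per zone, in an amortized sense.

**Improvement 2: High endurance forces structure.** If $e$ is large, then the periodic string embeds into its own shifts using only a few insertions and substitutions by heavier characters. By composing such embeddings, we squeeze the string between two fragments of a string with a much shorter period. Iterating shows that the boxes of the alignment graph either repeat or have simple distance matrices. Their total description is smaller than the trivial one by a factor of about $e$.

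**Improvement 3: Build matrices lazily.** The algorithm never computes this structure. It evaluates boxes recursively, and builds the distance matrix of a box once the time spent on that box pays for the construction. The savings from Improvement 2 cancel the factor $e$ from Improvement 1, leaving $k^{3/2+o(1)}$ amortized time per zone.

### 2.2 The Lower Bound

We encode satisfiability as a sequence of shortest-path instances in a layered graph, with few changes between consecutive instances. The batching construction of [CKW23] then combines them into one pair of strings.

### 2.3 Open Problems

Our algorithm uses both symmetry and the triangle inequality, and we make no claim about weights that lack either. We also do not know whether the factor $k^{o(1)}$ can be made polylogarithmic.

### 2.4 Outline

Section 3 collects the tools. Section 4 proves Main Theorem 1, and Section 5 proves Main Theorem 2.

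## 3 Preliminaries

We use a RAM that adds, subtracts, and compares weights in constant time. Characters are polynomially bounded integers. Throughout, $w$ is a normalized metric, and $\mathrm{ed}$ without a superscript is the unit-cost distance. We write $U^\infty$ for the two-way infinite repetition of $U$. A string is *primitive* if it is not a power of a shorter string.

**Alignments and mass.** The *alignment graph* has vertices $[0..|X|]\times[0..|Y|]$. The edges from $(x,y)$ to $(x+1,y)$, $(x,y+1)$, and $(x+1,y+1)$ cost $w(X[x],\varepsilon)$, $w(\varepsilon,Y[y])$, and $w(X[x],Y[y])$. Vertex $(x,y)$ lies in *column* $x$, in *row* $y$, and on *diagonal* $y-x$. An alignment is a path from $(0,0)$ to $(|X|,|Y|)$.

The *mass* of a string is $\|S\|=\sum_i w(S[i],\varepsilon)\ge|S|$. The *offset* of a vertex is
$$\mathrm{off}(x,y)=\|Y[0..y)\|-\|X[0..x)\|.$$
By the triangle inequality, an edge changes the offset by at most its cost.

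**Fact 3.1** ([CKW23, Section 3]).

(a) *Alignments of $X$ onto $Y$ and of $Y$ onto $Z$ compose to an alignment of $X$ onto $Z$ of at most their total cost. It aligns two characters only if both were aligned to the same position of $Y$.*

(b) *For every character $a$, $\mathrm{ed}^w(aX,aY)=\mathrm{ed}^w(X,Y)=\mathrm{ed}^w(Xa,Ya)$.*

A *self-alignment* aligns $X$ onto itself without using an edge of diagonal $0$. By reflection, we assume that its vertices satisfy $y\ge x$. We write $\mathrm{selfed}^w(X)$ for the least cost of a self-alignment. By Fact 3.1(a), two alignments of $X$ onto $Y$ with no common diagonal edge have total cost at least $\mathrm{selfed}^w(X)$.

**Lemma 3.2.** *For an integer metric, in $O(n+k^2)$ time we can find an optimal alignment or report that its cost exceeds $k$. The same holds for self-alignments.*

*Proof.* The first statement is [Wan26, Theorem 1.1]. That algorithm keeps the farthest vertex found for each cost and offset, extends it along matches, and tries the outgoing edits. Its correctness needs one property: if $u\le u'$ coordinatewise and their offsets agree, then $u'$ is at least as close to the final vertex as $u$.

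This property persists in the subgraph $y\ge x$ without the edges of diagonal $0$. Let $v$ be the first vertex with $v\ge u'$ on a shortest path from $u$. It lies in the row or column of $u'$. The straight path from $u'$ to $v$ stays in the subgraph and costs $|\mathrm{off}(v)-\mathrm{off}(u)|$, which is at most the cost from $u$ to $v$. ∎

**Boundary matrices.** Give each edge a reverse edge whose cost exceeds the largest weight by one. By [GK25, Lemma 5.2], shortest paths are then monotone in both coordinates, and distances from $u$ to $v\ge u$ are unchanged. If one coordinate weakly increases from $u$ to $v$ and the other weakly decreases, then every monotone path from $u$ to $v$ is shortest.

The *box* $(A,B)$ is this augmented graph for strings $A,B$. Its *inputs* form the left and top sides, and its *outputs* form the bottom and right sides. Both are indexed by their diagonals. The matrix $\mathrm{BM}(A,B)$ of input-to-output distances is *Monge*, meaning that
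$$C_{i,j}+C_{i+1,j+1}\le C_{i,j+1}+C_{i+1,j}.$$
The *core* of a Monge matrix is the set of pairs $(i,j)$ where this inequality is strict. The *condensed representation* stores the first row, the first column, and the slack at each core element.

**Fact 3.3** ([GGK25, Theorem 1.2], [GK25, Lemma 4.4], [SMAWK87]). *Given two Monge matrices in condensed form, we can compute their min-plus product in condensed form in near-linear time in the input size. After near-linear preprocessing, a condensed matrix supports entry access in $\tilde O(1)$ time and min-plus multiplication by a vector in time near-linear in its dimensions.*

Consequently, the matrices of two boxes sharing a side can be combined in time near-linear in their condensed sizes. The combined matrix has four blocks. Two are submatrices of the given ones, and one is a min-plus product across the shared side. The fourth has empty core, since all its entries are costs of arbitrary monotone paths. The seams between the blocks contribute linearly many core elements.

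**Fact 3.4** ([CKW23, Section 4.2.2], with phrase length $\lceil\sqrt k\rceil$). *Suppose that $X$ and $Y$ have self-alignments with $O(k)$ edits. After $\tilde O(n+k^{5/2})$ preprocessing time, the distances from $(0,0)$, capped at $k$, can be propagated from any column $x$ to any column $x'\ge x$ in $\tilde O((x'-x)\sqrt k+k^{3/2})$ time. The underlying paths can be traced back within the same time.*

The term $k^{3/2}$ pays for plain dynamic programming on the two incomplete phrases.

**Consistent parsing.** We use the following property of recompression.

**Fact 3.5** ([Jeż15, I17]). *In $\tilde O(n)$ time, we can build a labelled parse tree of $X$ of height $O(\log n)$. Equal labels have equal subtrees, and each inner node has either two children or a run of equally labelled children. For every substring, there is a sequence of $O(\log n)$ runs of labels such that each occurrence of the substring is a concatenation of nodes with these labels. Each run consists of consecutive siblings.*

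We make the tree binary by repeatedly splitting each run of children at the largest power of two below its length. The height becomes $O(\log^2n)$. We call the labels *symbols*.

A node has *level $h$* if both of the following hold:

- it is a leaf or has mass at most $h$;
- it is the root or its parent has mass above $h/2$.

A node may have several levels. Counting parents depth by depth shows that a fragment of mass $m$ meets $\tilde O(1+m/h)$ level-$h$ nodes.

**Lemma 3.6.** *Consider the symbols of the level-$h$ nodes meeting a fragment $F$. All but $\tilde O(1)$ of them also label level-$h$ nodes*

(a) *inside any other given occurrence of $F$;*

(b) *inside the first $2p$ characters of $F$, if $F$ has period $p$.*

*Proof.* For (a), a proper descendant of a node supplied by Fact 3.5 has a counterpart in the other occurrence, and so does its parent. Any other node meeting $F$ either contains an end of one of the $O(\log n)$ runs, or consists of $2^j$ copies of the label of a run. These nodes have $\tilde O(1)$ symbols.

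For (b), suppose that $|F|>2p$, and let $s$ be the largest multiple of $p$ with $s\le|F|/2$. Apply (a) to the suffix starting at $s$ and the equal prefix. Then repeat with that prefix, which is shorter than $F$ by a constant factor. ∎

The tree of a fragment is obtained by joining the $\tilde O(1)$ maximal nodes inside it with $\tilde O(1)$ new nodes. Lemma 3.6 remains valid for these trees.

## 4 A Faster Algorithm for Metric Weights

We assume that $k$ exceeds a suitable constant. We write $a\lesssim b$ for
$$a\le b\cdot2^{O(\sqrt{\log k\log\log k})}\log^{O(1)}n.$$
Most of this section proves the following lemma. Section 4.5 derives Main Theorem 1 from it.

**Lemma 4.1.** *Given an alignment $\mathcal A$ of $X$ onto $Y$ and a self-alignment $\mathcal S$ of $X$, both of weighted cost below $k$, we can find an optimal alignment of $X$ onto $Y$ in time $\tilde O(n)+T$, where $T\lesssim k^{5/2}$.*

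If $k>n$, the quadratic dynamic program suffices. We therefore assume $k\le n$.

### 4.1 Zones, Lanes, and Endurance

Remove from $X$ all positions within $10k$ of an end of $X$ or of an edit of $\mathcal A$ or $\mathcal S$. Consider a remaining maximal interval, starting at $x$. There, $\mathcal S$ follows a diagonal $\hat p\ge1$, and $\mathcal A$ copies $X$ to $Y$. Let $Q$ be the primitive root of $X[x..x+\hat p)$. Around this interval, both strings are fragments of $Q^\infty$.

Trim the interval to a whole number of copies of $Q$, and call it a *zone* if it is nonempty. There are $O(k)$ zones, and $O(k^2)$ positions lie outside them.

For zone $z$, write $Q_z$ for its period and $M_z=\|Q_z\|$. Let $\theta_z$ be the offset of $\mathcal A$ in the zone. The offset of $\mathcal S$ there is $b_zM_z<k$ for a positive integer $b_z$.

The *lanes* of the zone are the diagonals on which the copies of $Q_z$ are in phase. Their edges cost zero, and their offsets are $\theta_z+jM_z$ for integers $j$. A *strip* is the region between two consecutive lanes. The margin of $10k$ ensures that every strip meeting the offsets $(-k,k)$ lies in the periodic region.

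**Definition 4.2.** Write $a\preceq b$ if $a=b$ or $\|b\|\ge\|a\|+\frac12$. This is a partial order on characters. An *embedding* of $S$ into $T$ is a strictly increasing map $f$ of positions with $S[x]\preceq T[f(x)]$. We write $S\preceq T$ if one exists.

The *endurance* $e(U)$ of a primitive string $U$ is the least integer $e\ge1$ for which no interval of $e|U|$ positions of $U^\infty$ has an embedding into $U^\infty$ with $0<f(x)-x<|U|$ throughout.

Let $m(x)$ be the signed mass of $U^\infty$ between positions $0$ and $x$. The *shift* of an embedding at $x$ is $m(f(x))-m(x)$. From $x$ to $x+1$, the shift is unchanged if the character at $x$ is matched and $f(x+1)=f(x)+1$. Otherwise it grows by at least $\frac12$. A primitive string differs from its proper rotations, so the shift in Definition 4.2 grows in every period. Hence $e(U)$ is finite.

We put $e_z=e(Q_z)$.

**Lemma 4.3.** *A path from $u$ to $v$ that crosses $2e_z$ periods of zone $z$ strictly inside a strip costs at least $|\mathrm{off}(v)-\mathrm{off}(u)|+\frac12$.*

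*Proof.* An edge costs at least $\frac12$ more than the increase in offset along it, unless it is an insertion or aligns $a$ to $b\succeq a$. A path consisting only of such exceptions would be an embedding excluded by the definition of $e_z$. Thus the cost is at least $\mathrm{off}(v)-\mathrm{off}(u)+\frac12$. The path also crosses at least $e_z|Q_z|$ rows, so exchanging $X$ and $Y$ gives the other sign. ∎

Let $d(v)$ be the distance from $(0,0)$ to $v$, capped at $k$. For a column $x$ and a real $\theta$, define
$$D(x,\theta)=\min\Big\{k,\ \min_{v\text{ in column }x}\big(d(v)+|\theta-\mathrm{off}(v)|\big)\Big\}.$$
This function is $1$-Lipschitz in $\theta$. Since an edge changes the offset by at most its cost, $D$ is nondecreasing in $x$, and $D(x,\theta)=k$ for $|\theta|\ge k$.

Moreover, $D(x,\mathrm{off}(v))=d(v)$ for $v$ in column $x$. Indeed, a path to another vertex $v'$ of that column can be *redirected* to $v$ at extra cost at most $|\mathrm{off}(v)-\mathrm{off}(v')|$. We either append insertions, or cut the path in the row of $v$ and append deletions.

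For a column $x$ of zone $z$, let
$$L_z(\theta)=\min\Big\{k,\ \min_{j\in\mathbb Z}\big(D(x,\theta_z+jM_z)+|\theta-\theta_z-jM_z|\big)\Big\}.$$
By Fact 3.1(b), $d$ is constant along each lane, so $L_z$ does not depend on $x$. Define the *depth* of column $x$ as
$$\sup_\theta\big(L_z(\theta)-D(x,\theta)\big)\ge0.$$
The supremum is attained at the offset of a vertex. Once the depth is zero, $L_z$ gives all values $d(v)$ in the rest of the zone.

Let $t_z$ be the number of periods until the depth is zero or the zone ends.

**Lemma 4.4.** $\sum_z(t_z/e_z)\,M_z^2=O(k^3\log^2k)$.

*Proof.* We first show that, over $2e_z$ periods, the depth either becomes zero or falls by at least $\frac12$. Let $v$ be a vertex in the later column with $d(v)<L_z(\mathrm{off}(v))$. A shortest path to $v$ touches no lane of the zone. If $u$ is a vertex of this path in the earlier column, then Lemma 4.3 gives
$$L_z(\mathrm{off}(v))-d(v)\le L_z(\mathrm{off}(u))-d(u)-\tfrac12.$$
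Hence $t_z/e_z=O(1+\rho_z)$, where $\rho_z$ is the total fall of the depth in zone $z$.

Fix an integer $b$ and a power of two $M$. Consider, in order, the zones with $b_z=b$ and $M\le M_z<2M$. For $|j|\le2k/M$, put $\theta_{z,j}=\theta_z+jM_z$, and let $D_{z,j}$ be the value of $D$ at this offset in zone $z$. Other values of $j$ do not affect $L_z$.

Let $z,z'$ be consecutive zones of this sequence. Since $D$ is nondecreasing in $x$, the depth at the start of $z'$ exceeds the depth at the end of $z$ by at most
$$\sup_\theta\big(L_{z'}(\theta)-L_z(\theta)\big)\le\sum_j\Big(\max\{0,D_{z',j}-D_{z,j}\}+|\theta_{z',j}-\theta_{z,j}|\Big).$$

The sequences $\theta_z$ and $bM_z$ are offsets along $\mathcal A$ and $\mathcal S$, so each has total variation at most $k$. As $bM\le k$, the total variation of $\theta_{z,j}$ is $O(k^2/(bM))$ for each $j$. The values $D_{z,j}$ lie in $[0,k]$ and can fall only by as much as $\theta_{z,j}$ moves. Their total rise is therefore also $O(k^2/(bM))$.

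Summing over $j$, and adding the initial depth of at most $k$, we get $\sum\rho_z=O(k^3/(bM^2))$ for these zones. Summing over $b$ and $M$ gives $\sum_z\rho_zM_z^2=O(k^3\log^2k)$. Finally, $\sum_zM_z^2=O(k^3)$. ∎

### 4.2 The Structure of Strings with High Endurance

Say that $S$ is *$d$-enclosed by $V$* if $A\preceq S\preceq B$ for some fragments $A,B$ of $V^\infty$ with $\|B\|-\|A\|\le d$. Let $\lambda=C\log k$ for a sufficiently large constant $C$.

**Lemma 4.5.** *Let $U$ be primitive, with mass $M\le k$ and endurance $e\ge\lambda^7$. There is a primitive string $V$ with $\|V\|\le\lambda^7M/e$ such that every fragment $S$ of $U^\infty$ is $\lambda^7(M+\|S\|)/e$-enclosed by $V$.*

*Proof.* We identify a real interval with the set of positions $x$ of $U^\infty$ whose coordinate $m(x)$ lies in it. The *drift* of an embedding on an interval is its largest shift there minus its smallest. A drift is either zero or at least $\frac12$. Shifts add under composition, and both the domain and the image of an embedding can be translated by multiples of $M$.

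**Step 1: Every shift can be realized coarsely.** Put $\eta=\lambda M/e$. We claim that for every real $\sigma$, there is an embedding $f_\sigma$ of $[-8M,9M]$ whose shifts are all within $\eta$ of $\sigma$.

By Definition 4.2, some embedding of $e-1$ periods has all its shifts in $(0,M)$. Cut it into $\Omega(e)$ translates of embeddings of $[-10M,10M]$. The shifts of these pieces span intervals of length at least $\frac12$ with disjoint interiors. Some $r=\Omega(e/\log k)$ of the intervals have lengths in a common range $[\nu,2\nu]$. Their union $E$ has measure at least $r\nu$.

Raikov's theorem [Rai39] states that nonempty compact sets $E_1,E_2\subseteq\mathbb R/M\mathbb Z$ satisfy $|E_1+E_2|\ge\min\{M,|E_1|+|E_2|\}$. Hence every $\sigma$ is, modulo $M$, a sum of $j=\lceil M/(r\nu)\rceil$ points of $E$.

Compose the corresponding pieces. The total error is at most $2\nu j\le4M/r\le\eta$. All intermediate images have diameter at most $18M$, so each fits in a translate of the next domain. This proves the claim. It also shows that every character has mass at most $2\eta$.

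**Step 2: Slots and moves.** Let $N$ be a power of two with $L=M/N\ge\lambda^5\eta$. For $I\in[0..N)$, *slot* $I$ is the interval $[IL,(I+1)L)$, and its *neighborhood* is $[(I-7)L,(I+8)L]$. Let
$$\mathcal D=\{\pm2^i\cdot4\eta:i\ge0\}\cap[-L,L].$$

A *move* from $I$ to $J$ with parameter $d\in\mathcal D$ applies $f_{(J-I)L+d}$. Its *displacement* is its shift at the first position of slot $I$, minus $(J-I)L$. This number is within $\eta$ of $d$. Its drift is taken on the neighborhood of $I$.

Let $\kappa(I,J)$ be the largest drift of a move from $I$ to $J$ or from $J$ to $I$. The moves use $O(N\lambda)$ maps, each of total drift at most $2\eta$. Therefore
$$\sum_{I,J}\kappa(I,J)=O(N\lambda\eta).\tag{1}$$

Call $I$ *quiet* if $\kappa(I,J)=0$ for some $J$. The moves with parameters $\pm4\eta$ then produce two overlapping exact copies of the neighborhood of $I$, apart from its last character. That fragment thus has a period of mass at most $10\eta$.

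Choose the largest admissible $N$ for which at least half of the slots are not quiet, or $N=1$ if there is none. Then one of the following holds:

- $L<2\lambda^5\eta$;
- at least half of the slots have a period of mass at most $10\eta$.

Indeed, if $2N$ is admissible, then more than half of its slots are quiet, and the neighborhood of each covers its parent slot.

**Step 3: Shifts between slots can be realized precisely.**

*Claim.* There are numbers $a(I)\ge0$ with $\sum_Ia(I)=O(\lambda^4\eta)$ and the following property. Whenever $|\tau-(J-I)L|\le2L$, the interval $[IL,(I+3)L]$ has an embedding whose shifts are all within $a(I)+a(J)$ of $\tau$.

If $N\le\lambda^4$, take $a(I)=\eta$ and use $f_\tau$. Otherwise, at least half of the slots are not quiet.

*Hubs.* For each slot $I$ that is not quiet, apply the pigeonhole principle to the largest third of the values $\kappa(I,J)$. This gives a power of two $c$ such that

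- $\kappa(I,J)\le c$ for at least two thirds of all $J$, and
- $\kappa(I,J)\in(c/2,c]$ for $\Omega(N/\lambda)$ slots $J$.

Some $\Omega(N/\lambda)$ slots share the same $c$. Call them *hubs*. By (1), $c=O(\lambda^3\eta/N)$.

For any two hubs, some slot has $\kappa\le c$ with both. We can therefore *transfer* from any hub to any hub, including itself, by two moves of drift at most $c$. Giving both moves a parameter $d$ of our choice makes their total displacement $2d\pm2\eta$.

*Loops.* By averaging, there are a difference $\sigma$, a parameter $d$, and $\Omega(N/\lambda^3)$ hubs $I$ with the following property. The *loop* from $I$ to $I+\sigma$ with parameter $d$, and back with parameter $-d$, consists of two moves of drift at most $c$, one of which has drift above $c/2$.

The displacement of this loop lies in $[-2\eta,2\eta]$. It is nondecreasing in $I$, because all these loops use the same two maps. It grows by at least $c/2$ across the neighborhood of each of these hubs. Keeping every twentieth hub, we obtain a sequence of hubs whose loop displacements have $q=\Omega(N/\lambda^3)$ successive increments. Each increment is at least $c/2$, and their sum is at most $4\eta$.

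*Switches.* Put $g_0=16\eta/q$, and consider $g=2^ig_0\le8\eta$ with $i\ge0$. Form groups of $\lfloor qg/(8\eta)\rfloor$ consecutive increments. There are at least $4\eta/g$ groups. Hence there are hubs $I_1,I_2$ whose loop displacements differ by a *gap* between $cg/(2g_0)$ and $g$.

A *switch* transfers to $I_1$ and then to $I_2$. When it is off, it takes the loop at $I_1$. When it is on, it takes the loop at $I_2$. Turning it on adds its gap to the total displacement.

For each $g$, take just enough copies of its switch for their gaps to sum to at least $20g$. In total, we have $O(\lambda(1+g_0/c))$ switches, and their gaps sum to $O(\eta)$. By turning switches on greedily, in decreasing order of $g$, we can add any amount in $[0,80\eta]$ up to an error of $g_0$.

*The route.* Let $\tau'=\tau-(J-I)L$. Write $\kappa(I)$ for the minimum of $\kappa(I,H)$ over hubs $H$. Compose the following moves.

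1. Move from $I$ to a hub attaining $\kappa(I)$, with parameter $4\eta$.
2. Bring the total displacement within $10\eta$ of $\tau'-40\eta$. This takes $O(\lambda)$ transfers, each with the largest parameter $d$ for which $2d$ does not overshoot.
3. Pass through all the switches, initially off. Give their transfers parameters $\pm4\eta$, choosing the signs so that the total displacement at hubs stays within $12\eta$ of $\tau'-40\eta$.
4. Transfer in the same way to a hub attaining $\kappa(J)$, and move to $J$ with parameter $4\eta$.

The total displacement falls short of $\tau'$ by an amount in $[0,80\eta]$. Turn on switches to correct it up to $g_0$. The sum of all drifts, plus $g_0$, is at most $a(I)+a(J)$, where
$$a(I)=\kappa(I)+O(\lambda(c+g_0)).$$
By (1), $\sum_I\kappa(I)=O(\lambda^2\eta)$, so $\sum_Ia(I)=O(\lambda^4\eta)$.

All partial displacements are at most $3L+O(\eta)$ in absolute value, and the accumulated drift is much smaller than $L$. By induction along the route, the image of $[IL,(I+3)L]$ stays in the neighborhood of the current slot. The error in each move is thus at most its drift, which proves the claim.

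**Step 4: The enclosure.** Choose a slot $J_0$ with $a(J_0)=O(\lambda^4\eta/N)$, and let $W$ be its string. In the second case of Step 2, choose $J_0$ among the periodic slots and trim $W$ to a whole number of periods. In both cases, $L/2\le\|W\|\le L+2\eta$, and the primitive root $V$ of $W$ has mass $O(\lambda^5\eta)$.

Extend the slots and the numbers $a(I)$ periodically, and put $\alpha(I)=a(I)+a(J_0)$.

To obtain $A\preceq S$, embed copies of $W$ one after another. Suppose that the next free position lies in slot $I$. Apply the claim to $W$ and the position following it, aiming the start of $W$ at mass $\alpha(I)$ beyond the free position. The copy then begins no earlier than the free position and uses up mass at most $\|W\|+2\alpha(I)$.

To obtain $S\preceq B$, suppose that the next character of $S$ lies in slot $I$. Apply the claim, aiming this character at mass $\alpha(I)$ beyond the start of $W$. A prefix of mass at least $\|W\|-2\alpha(I)$ lands inside $W$. Continue with a new copy of $W$.

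In both constructions, truncate the last copy where $S$ ends. Each slot starts $O(1)$ steps per period, and each step loses $O(\alpha(I))$ mass. The truncation loses a further $O(\eta)$. Hence
$$\|B\|-\|A\|=O\big(\lambda^4\eta\,(1+\|S\|/M)\big),$$
as required. ∎

An enclosure forces most of a string to be exactly periodic, unless the enclosing string has high endurance itself.

**Lemma 4.6.** *Let $S$ be $d$-enclosed by a primitive string $U$. Then $S$ splits into $O(1+d/\|U\|)$ pieces $S_i$, where $S_i$ is $d_i$-enclosed by $U$ and $\sum_id_i\le d$. Each piece either is a fragment of $U^\infty$ or has mass at most $e(U)\|U\|+d_i$.*

*Proof.* Compose the embeddings $A\preceq S\preceq B$ into an embedding $f$ between fragments of $U^\infty$. Its shift is nondecreasing and grows by at most $d$. Split $A$ into maximal intervals on which $f(x)-x$ either equals a fixed multiple of $|U|$ or lies strictly between two consecutive multiples. There are $O(1+d/\|U\|)$ intervals.

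Cut $S$ and $B$ just before and just after the image of each interval. This yields triples $A_i\preceq S_i\preceq B_i$, some with $A_i$ empty. Put $d_i=\|B_i\|-\|A_i\|$.

On an interval of the first kind, $A_i=B_i$, so antisymmetry gives $S_i=A_i$. In every other triple, $|A_i|<e(U)|U|$ by Definition 4.2, so $\|S_i\|\le e(U)\|U\|+d_i$. ∎

### 4.3 Boxes with Sparse Cores

Let $\Delta_V(S)$ be the least unit-cost edit distance from $S$ to a fragment of $V^\infty$. We have
$$\Delta_V(S_1)+\Delta_V(S_2)\le\Delta_V(S_1S_2)\le\Delta_V(S_1)+\Delta_V(S_2)+|V|.\tag{2}$$
If $S$ is $d$-enclosed by $V$, then $\Delta_V(S)\le2d$, because each edit of an embedding adds mass at least $\frac12$. Define
$$\gamma(A,B)=\min\Big\{|A|+|B|,\ \min_{V\ne\varepsilon}\big(|V|+\Delta_V(A)+\Delta_V(B)\big)\Big\}.$$
This quantity does not increase when we pass to substrings.

**Lemma 4.7.** *A contiguous submatrix of $\mathrm{BM}(A,B)$ with at most $N$ rows and columns has $O(N\gamma\log N)$ core elements, where $\gamma=\gamma(A,B)$.*

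*Proof.* A potential core element $(i,j)$ involves two adjacent inputs and two adjacent outputs. Suppose first that one of these inputs lies to the right of, or below, one of these outputs. Apart from $O(N)$ choices of $(i,j)$, this then holds for all four pairs, and the Monge inequality is an equality. We may thus assume that all four distances are attained by forward paths.

The two substrings compared along any diagonal have equal length and unit-cost edit distance $O(\gamma)$. Hence the input and output of that diagonal are joined by a *guide*: a path with $O(\gamma)$ edits that stays within $O(\gamma)$ of the diagonal.

Fix the difference $j-i$, and let $s=|j-i|$. Differences with $s=O(\gamma)$ contribute $O(N\gamma)$ elements. For larger $s$, group the indices $i$ into intervals of length $\lfloor s/3\rfloor$. For each group, choose a guide whose diagonals lie strictly between those of the group's inputs and those of its outputs. We show that the group contains $O(\gamma)$ core elements.

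Let $u$ be input $i$ and $v$ be output $j$. By planarity, a shortest path from $u$ to $v$ meets the guide. The meeting vertex lies on a maximal run of matches of the guide, possibly a single vertex.

Suppose that both ends of this run lie outside the rectangle spanned by $u$ and $v$. The run then crosses two opposite sides of the rectangle and extends beyond both. For each of the four input-output pairs, one of the compared strings is therefore a substring of the other. Each distance equals the difference of offsets, with the same sign in all four cases, so $(i,j)$ is not in the core.

Thus, for a core element, an end of the run lies in the rectangle. By Fact 3.1(b), some shortest path from $u$ to $v$ passes through that end.

Now let $(i,j)$ and $(i',j')$ be core elements of the group with $i<i'$, and hence $j<j'$. Summing Monge inequalities gives $C_{i,j}+C_{i',j'}<C_{i,j'}+C_{i',j}$. So their shortest paths cannot share a vertex. Since the guide has $O(\gamma)$ ends of runs, the group has $O(\gamma)$ core elements.

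Each difference has $O(1+N/s)$ groups, and there are $O(N)$ differences. Summing proves the lemma. ∎

For a primitive fragment $Q$ of $X$, form the tree of $Q^2$ by joining two copies of the tree of $Q$. For $1\le h\le4\|Q\|$, let $\mathcal N$ be the set of level-$h$ nodes of these two trees, and let $\mathcal B$ be the set of their symbols. The next lemma is where high endurance pays off.

**Lemma 4.8.** *If $M=\|Q\|\le k$ and $\mu=M/e(Q)$, then*
$$\sum_{A\in\mathcal N}\sum_{B\in\mathcal B}\gamma(A,B)\lesssim\frac{M\mu}{h}.$$

*Proof.* Put $K=\lambda^7\cdot2^{\sqrt{\log k\log\log k}}$. Starting with $U_0=Q$, apply Lemma 4.5 as long as the endurance is at least $K$. This gives strings $U_0,\dots,U_r$ with decreasing masses $M_i$ and endurances $e_i$. Here $e_r<K$ and $r=O(\sqrt{\log k/\log\log k})$. In particular, $K\lambda^{O(r)}\lesssim1$.

Let $E_i=\min\{e_0,\dots,e_{i-1}\}$. Chaining the enclosures shows that, for $j<i\le r$, every fragment $S$ of $U_j^\infty$ satisfies
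$$\Delta_{U_i}(S)\lesssim(M_j+\|S\|)/E_i.\tag{3}$$

**Decompositions.** For each $i\in[1..r]$, we split $Q^2$ into *runs* and *rough pieces* with the following properties.

- For each $j\in[1..i]$, there are $\lesssim\mu/M_j$ runs of order $j$. These are fragments of $U_j^\infty$.
- There are $\lesssim\mu/M_i$ rough pieces, of total mass $\lesssim\mu e_i$. They are enclosed by $U_i$ with total parameter $\lesssim\mu$.

For $i=1$, use Lemmas 4.5 and 4.6, noting that $M_1\lesssim\mu$. For the next stage, consider a rough piece that is $d$-enclosed by $U_i$. Its enclosing fragments have mass $O(e_iM_i+d)$. Applying Lemma 4.5 to them shows that the piece is $O(\lambda^7(M_i+d))$-enclosed by $U_{i+1}$. These parameters sum to $\lesssim\mu$, and Lemma 4.6 gives the next decomposition. Each stage loses a factor of $O(\lambda^7)$.

**Counting symbols.** By Lemma 3.6(b), every symbol of $\mathcal B$ has a representative among the following level-$h$ nodes:

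- those meeting a rough piece;
- those inside the first two periods of a run;
- $\tilde O(1)$ further nodes per run.

The $j$-th decomposition therefore gives $|\mathcal B|\lesssim\mu/M_j+\mu e_j/h$. We also have $|\mathcal B|\le|\mathcal N|\lesssim M/h=\mu e_0/h$. Choosing the index $j\le i$ with the smallest $e_j$ yields
$$|\mathcal B|\lesssim\frac{\mu}{M_i}+\frac{\mu E_{i+1}}h\qquad(1\le i\le r).\tag{4}$$

Suppose that no $i\in[1..r]$ satisfies $M_iE_{i+1}\le h$. Then $|\mathcal B|\lesssim\mu K/h$, and this also holds if $r=0$. The bound $\gamma(A,B)\le2h$ finishes the proof in this case.

Otherwise, take the smallest such $i$ and put $V=U_i$. By (4) at $i$, and at $i-1$ if $i>1$,
$$|\mathcal B|\lesssim\mu/M_i\qquad\text{and}\qquad|\mathcal B|\lesssim\mu E_i/h.\tag{5}$$

**Distances to $V^\infty$.** Each position lies in $\tilde O(1)$ nodes, so (2) and (3) give
$$\sum_{A\in\mathcal N}\Delta_V(A)\lesssim M/E_i.$$

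We next show that $\sum_{B\in\mathcal B}\Delta_V(B)\lesssim\mu$. Cut the representatives along the $i$-th decomposition and apply (2). There are $\lesssim\mu/M_i$ cuts, each contributing $|V|\le M_i$. The parts within rough pieces contribute $\lesssim\mu$, and those within runs of order $i$ contribute nothing.

Within a run of order $j<i$, the nodes in the first two periods contribute $\lesssim M_j$. There are $\tilde O(1)$ other parts, each a single character or of mass at most $h$. By (3), they contribute $\lesssim M_j+h/E_i$. The minimality of $i$ gives $h/E_i<M_{i-1}\le M_j$. Hence the runs of each order contribute $\lesssim\mu$ in total.

Finally, the sum in the lemma is at most
$$|\mathcal N||\mathcal B||V|+|\mathcal B|\sum_{A\in\mathcal N}\Delta_V(A)+|\mathcal N|\sum_{B\in\mathcal B}\Delta_V(B).$$
By (5) and the last two estimates, each term is $\lesssim M\mu/h$. ∎

### 4.4 An Algorithm for Strings with Small Self-Edit Distance

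*Proof of Lemma 4.1.* We propagate the values $d(v)$ from left to right. Composing $\mathcal A^{-1}$, $\mathcal S$, and $\mathcal A$ gives a self-alignment of $Y$ of cost $O(k)$. Thus Fact 3.4 handles all columns outside the zones in $\tilde O(n+k^{5/2})$ time.

**Crossing a zone.** Let $P_{z,j}$ be the submatrix of $\mathrm{BM}(Q_z^{2^j},Q_z^{2^j+1})$ on diagonals $0,\dots,|Q_z|$. It describes one strip over $2^j$ periods. A path that leaves a strip and returns can be shortcut along a lane, so $P_{z,j+1}$ is the min-plus square of $P_{z,j}$.

To advance by $2^j$ periods, we apply $P_{z,j}$ in each of the $O(k/M_z)$ strips meeting the offsets $(-k,k)$. We then take the minimum with $L_z$. This is correct because $L_z$ is an upper bound on $d$, and every path that improves on it stays within one strip.

We advance by $1,2,4,\dots$ periods, finishing with the binary expansion of the remainder. If the depth becomes zero, we stop and use $L_z$ at the end of the zone. Counted over all strips, we process
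$$T_z=O(t_zk/M_z)$$
periods. Apart from applying the matrices, a zone takes $\tilde O(k)$ time.

**Lazy evaluation.** A *type* is either a box given by a pair of symbols or a matrix $P_{z,j}$ with $j\ge1$. Every type other than a single cell has two *halves*.

- For a pair of symbols, split the heavier one among those that are not leaves.
- For $P_{z,j}$, both halves are $P_{z,j-1}$. We evaluate $P_{z,0}$ through the box $(Q_z,Q_z^2)$, giving its unused inputs the value $k$.

All zones share one dictionary of types. Initially, only single cells are *built*. A built type is applied to a vector by Fact 3.3. Any other type is applied by applying its two halves in order.

At the end of the $t$-th visit to an unbuilt type of dimension $N$, we build its condensed matrix if both halves are built and their total size is at most $tN$. This is the usual rent-or-buy rule.

Give each type the parameter $\gamma$ of its underlying box. By Lemma 4.7 and the monotonicity of $\gamma$, induction on types shows that a type is built after $O(\gamma\log n)$ visits. Charge the application of a built half to the visit that requested it. A type visited $t$ times then costs
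$$\tilde O(N\min\{t,\gamma\})\tag{6}$$
in total, including its construction.

Put $\mu_z=M_z/e_z$ and $R_z=T_zM_z^2\mu_z/k^{3/2}$. By Lemma 4.4,
$$\sum_zR_z=O\Big(k^{-1/2}\sum_z(t_z/e_z)M_z^2\Big)\lesssim k^{5/2}.\tag{7}$$

**The cost of the matrices $P_{z,j}$.** Their parameter satisfies $\gamma\lesssim2^j\mu_z$. This follows from Lemma 4.5 if $e_z\ge\lambda^7$, and from the string lengths otherwise. The matrix $P_{z,j}$ is visited at most $T_z/2^j$ times. By (6), its cost is
$$\lesssim M_z\min\{T_z/2^j,\,2^j\mu_z\}\le M_z\sqrt{T_z\mu_z}\le k^{3/2}+R_z.$$
Over all $z$ and $j$, this sums to $\lesssim k^{5/2}$.

**The cost of pairs of symbols.** Fix a power of two $h$, and consider the pairs whose split symbol has mass in $(h/2,h]$. They have dimension $O(h)$. When such a pair is reached, both of its nodes have level $h$. Indeed, the parent of the other node, if it exists, was split earlier and is at least as heavy as the node being split now.

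Let $\mathcal N_z$ and $\mathcal B_z$ be the level-$h$ nodes and symbols for $Q_z$. A *lifetime* of a symbol is a maximal interval of consecutive zones $z$ for which it lies in $\mathcal B_z$. We claim that there are $\tilde O(k)$ lifetimes.

As $(x,y)$ follows $\mathcal S$, a run of matches rotates the string $X[x..y)$, and an edit changes it by at most one character at each end. Suppose that $\mathcal S$ makes $u$ edits between zones $z-1$ and $z$. Then $Q_z$ is a concatenation of $O(u+1)$ characters and fragments of $Q_{z-1}^\infty$. Both parts of Lemma 3.6 together give
$$|\mathcal B_z\setminus\mathcal B_{z-1}|=\tilde O(u+1).$$
The first zone has $O(k)$ symbols, so the claim follows.

Call $A\in\mathcal B_z$ *cheap in $z$* if $h\sum_{B\in\mathcal B_z}\gamma(A,B)\le k^{3/2}$. The first time that $A$ is cheap in a lifetime, we pay the full bound $\tilde O(h\gamma(A,B))$ from (6) for both $(A,B)$ and $(B,A)$, for all $B\in\mathcal B_z$. These payments total $\tilde O(k^{5/2})$.

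If two symbols are cheap in the same zone, then both were present at the later of their two payments. Their pair has therefore been paid for.

It remains to count visits to pairs with a symbol that is not cheap in the current zone. By Lemma 4.8, $\lesssim M_z\mu_z/k^{3/2}$ nodes of $\mathcal N_z$ have such symbols. Each is paired with $\tilde O(M_z/h)$ nodes. Each pair of nodes is visited at most $T_z$ times, at cost $\tilde O(h)$ per visit. The total in zone $z$ is $\lesssim R_z$. Summing over $z$ by (7), and then over $h$, gives $\lesssim k^{5/2}$.

**Recovering the alignment.** We store all propagated vectors and trace them backwards. A value supplied by $L_z$ is realized by following a lane and redirecting the path, as in Section 4.1.

Inside a built type, we find a vertex of the path on the side shared by its halves and recurse. Only candidates in the rectangle spanned by the two endpoints need to be examined. Each recursion depth thus takes time near-linear in the length of the path, and the whole recovery takes $\tilde O(n+k^2)$ additional time. ∎

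### 4.5 From Small Self-Edit Distance to Arbitrary Strings

The following recursion adapts the locality argument of [CKW23] in the manner of [GK25].

*Proof of Main Theorem 1.* The function $\hat w=\lceil w\rceil$ is an integer metric with $w\le\hat w\le2w$. Its values up to any given threshold can be found by binary search. Lemma 3.2, with doubling thresholds, therefore yields an alignment $\mathcal A$ of $w$-cost at most $2k$ in $\tilde O(n+k^2)$ time. If the threshold exceeds $2n$, we use the quadratic dynamic program instead.

We turn $\mathcal A$ into an optimal alignment recursively. If its cost is zero or $|X|\le1$, we solve the instance directly. Otherwise, let $a$ be its cost rounded up, and proceed as follows.

1. Split $\mathcal A$ at a vertex in column $x=\lfloor|X|/2\rfloor$. Optimize both parts recursively, and let $\mathcal A'$ be their concatenation.
2. By binary search and Lemma 3.2, find $\ell\le x$ such that $\mathrm{selfed}^{\hat w}(X[\ell..x))\le12a$, and either $\ell=0$ or this inequality fails for $\ell-1$. Find $r\ge x$ symmetrically.
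3. Replace the part of $\mathcal A'$ from its first vertex in column $\ell$ to its last vertex in column $r$ by an optimal alignment. Concatenating the two self-alignments from Step 2 lets us use Lemma 4.1 with threshold $25a$.

For correctness, let $\mathcal O$ be an optimal alignment. Suppose that $\ell>0$ and that $\mathcal O$ and $\mathcal A'$ share no diagonal edge between columns $\ell-1$ and $x$. Their offsets lie in $[-a,a]$, so insertions of total cost at most $4a$ give these two subpaths common endpoints. By Fact 3.1(a), $\mathrm{selfed}^w(X[\ell-1..x))\le6a$. This contradicts the choice of $\ell$.

Hence $\mathcal O$ meets the replaced part of $\mathcal A'$ no later than the splitting vertex. If $\ell=0$, they meet at the origin. Symmetrically, $\mathcal O$ meets the replaced part no earlier than the splitting vertex. Both halves of $\mathcal A'$ are optimal, so we may reroute $\mathcal O$ along $\mathcal A'$ before the first meeting point and after the second. Thus Step 3 produces an optimal alignment.

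The recursion has depth $O(\log n)$. At each depth, the lengths sum to $O(n)$ and the values $a$ sum to $O(k)$. The running time follows from Lemma 4.1. ∎

## 5 From SETH to Bounded Edit Distance with Metric Weights

SETH states that for every $\delta>0$, there is a clause width $s$ such that $s$-SAT on $\nu$ variables cannot be solved in $O(2^{(1-\delta)\nu})$ time. We use the second half of the reduction in [CKW23] as a black box.

**Fact 5.1** ([CKW23, Section 7]). *Let $X_1,\dots,X_m$ have length $x$, with consecutive strings at Hamming distance at most $h$, where $h\ge1$. Let $Y$ have length $y\ge x$ and use a disjoint alphabet. Suppose that all edit costs are symmetric and lie in $[1,2]$, that characters of the $X_i$ have mass $1$, and that characters of $Y$ have mass $2$.*

*For $\theta\in[2y-x,2y-x+1)$, deciding $\min_i\mathrm{ed}^w(X_i,Y)\le\theta$ reduces, in time linear in the output, to one instance with threshold $O(mh+y)$ and length $O(m(mh+y))$. All new edits cost $1$.*

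*Proof of Main Theorem 2.* We first construct a batch of layered problems and then apply Fact 5.1.

**Layers.** Let $c_1,\dots,c_x$ be polynomially bounded integer functions on $[0..W]$, which we call *layers*. Consider minimizing $\sum_ic_i(z_i)$ over $0\le z_1\le\dots\le z_x\le W$.

To express this by strings, take $Y$ with $y=x+W$ distinct characters. Represent the $i$-th layer $c_i$ by a character whose substitution with the $(i+z)$-th character of $Y$ costs $1+(c_i(z)+B)/B'$. Here $B$ bounds all values $|c_i(z)|$, and $B'=2Bx+1$. Give all other substitutions cost $2$, and use the masses from Fact 5.1.

Alignments without deletions correspond to the sequences $(z_i)$, and they cost
$$2y-x+\frac1{B'}\sum_i(c_i(z_i)+B)<2y-x+1.$$
Every other alignment costs at least $2y-x+2$. Changing one layer changes one character.

Large values of $c_i$ forbid positions. We can also charge an arbitrary price for each unit advance $z\to z+1$ between two consecutive layers. To do so, add the prefix sums of the prices to the later layer and subtract them from the earlier one.

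In particular, we can allow an advance only from even positions, then only from odd positions, and then require an even position. Measuring positions in units of two, we obtain a *step*: the path either stays for free or advances by one at a prescribed price.

**Ramps.** Fix a clause width $s$, a small constant $\xi>0$, and powers of two $\tau\ge\Lambda$ and $K=\Theta((\tau\Lambda)^\xi)$. Put $N=8(2K)^{2s}$. Below, exponents in $K^{O(1)}$ depend only on $s$, while other constants may also depend on $\xi$.

A *$u$-ramp*, for $0\le u\le N$, contains for each $i\in[0..\Lambda)$ exactly $u$ steps of price $2i\tau$ and $N-u$ steps of price $(2i+1)\tau$.

Given $\ell\in[0..\Lambda)$, add $2\ell\tau z$ to the first layer and subtract it from the last. This lowers the price of every advance by $2\ell\tau$. Add a constant so that taking exactly the steps of negative price costs zero. A path of cost below $\tau$ then advances by $\ell N+a$ in each $u$-ramp, where the *extra advance* $a\in[0..u]$ can be chosen at no cost.

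The path starts at $Nv$, for any $v\in[0..\tau\Lambda)$. To *store* a number in $[0..u]$, we take it as the extra advance of a $u$-ramp. To *release* it, we use another $u$-ramp and require the two extra advances to sum to $u$.

We store at most two numbers at a time: a flag in $\{0,N/2\}$, using $u=N/2$, and a state in $[0..N/8]$, using $u=N/8$. After $j$ ramps, the position is
$$N(v+j\ell)+\text{flag}+\text{state}+\text{a known constant}.$$
A layer can therefore read the flag, the state, and $v+j\ell$. The restrictions needed for storing and releasing are conditions on the position modulo $N$.

**Checking a formula.** We encode an assignment by a phase $\varphi\in[0..\Lambda)$, a block index $I\in[0..\tau)$, and the numbers $v$ and $\ell$. The bits of $\varphi$ and $I$ are variables.

For each of $v$ and $\ell$, take a maximal initial sequence of the primes in $[K,2K]$ whose product fits in its range. Each residue supplies $\log K$ variables through its lowest bits. By the Chinese remainder theorem, we represent every assignment of $\nu$ variables, where
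$$2^\nu\ge\tau^2\Lambda^3/K^{O(1)}.$$
There are only constantly many primes.

The layers form $\tau$ blocks. Block $I$ first stores a flag and charges $1$ if the flag is zero. Then, for each set of at most $s$ primes, with product $P$, it stores a state, passes a $0$-ramp, and releases the state. Finally, it releases the flag.

When the flag is nonzero, the layers just before and just after each $0$-ramp impose two requirements.

- The state encodes $(\alpha,\beta)\in\mathbb Z_P^2$ with $\alpha+j\beta\equiv v+j\ell\pmod P$, where $j$ is the current number of ramps.
- Every clause whose variables are determined by $\varphi,I,\alpha,\beta$ is satisfied.

The first requirement holds for two consecutive values of $j$, so it forces $(\alpha,\beta)\equiv(v,\ell)$. Every clause is checked for some set of primes. Hence a path of cost at most $\tau-1$ exists if and only if some $I$ and $v$ complete $(\varphi,\ell)$ to a satisfying assignment.

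**The batch.** Both the number of layers and the range $W$ are $\tau\Lambda K^{O(1)}$. List the instances for all pairs $(\varphi,\ell)$ in lexicographic order.

Changing $\ell$ changes two layers, and changing $\varphi$ changes $O(\tau)$ layers. Spread each change of $\varphi$ over $O(\Lambda)$ intermediate instances whose first layer forbids all positions. The batch then has $m=O(\Lambda^2)$ strings, and consecutive strings differ in $h=O(\tau/\Lambda)$ characters.

Fact 5.1 gives an instance with threshold at most $k_0K^{O(1)}$ and length at most $n_0K^{O(1)}$, where
$$k_0=\tau\Lambda,\qquad n_0=\tau\Lambda^3,\qquad\sqrt{n_0k_0^3}=\tau^2\Lambda^3.$$
Its edit costs are symmetric and lie in $[1,2]$, so they form a metric. Their common denominator $B'$ has $O(\log n)$ bits. Writing the strings and the whole weight table takes $(n_0+k_0^2)K^{O(1)}$ time.

For $\frac12\le\kappa<1$, choose $\tau\ge\Lambda$ with $k_0=\Theta(n_0^\kappa)$. The construction time is then polynomially smaller than $\tau^2\Lambda^3$. With $\xi$ small enough, an algorithm that violates the theorem solves $s$-SAT in time $O(2^{(1-\delta')\nu})$, where $\delta'>0$ does not depend on $s$. This contradicts SETH.

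For $\kappa<\frac12$, use the instances for exponent $\frac12$, which have length at most $n^{2\kappa}\le n$. For $\kappa=1$, use an exponent sufficiently close to $1$. ∎
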